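\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\bD{{\mathbf{D}}}
\newcommand\bR{{\mathbf{R}}}
\newcommand\bd{{\mathbf{d}}}
\newcommand\bmm{{\mathbf{m}}}
\newcommand\bu{{\mathbf{u}}}
\newcommand\bv{{\mathbf{v}}}
\newcommand\bw{{\mathbf{w}}}
\newcommand\bz{{\mathbf{z}}}
\newcommand\res{{\upharpoonright}}
\newcommand\cat{{}^\frown}

\begin{document}

\title{Defining the c.e.\ degrees in the d.c.e.\ Turing degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the class of computably enumerable degrees is first-order
definable, without parameters, in the partial order of the d.c.e.\ Turing
degrees. It follows that the theory of the d.c.e.\ degrees is computably
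isomorphic to true first-order arithmetic.
\end{abstract}

\maketitle

\section{Introduction}

A set $D$ is \emph{d.c.e.} if it is the limit of a computable sequence of
finite sets $D_s$, starting from $D_0=\varnothing$, in which each number
enters at most once and leaves at most once. If no number ever leaves, then
$D$ is \emph{c.e.} The Turing degrees of the d.c.e.\ sets form an upper
semilattice $\bD_2$, which contains the upper semilattice $\bR$ of the c.e.\
degrees. A degree in $\bD_2\setminus\bR$ is \emph{properly} d.c.e.

These sets make up the second level of Ershov's hierarchy~\cite{Er68}.
Cooper~\cite{Co71} showed that $\bR\neq\bD_2$, and elementary differences
between the two structures were found by Arslanov~\cite{Ar85}, by
Downey~\cite{Do89}, and by Cooper, Harrington, Lachlan, Lempp and
Soare~\cite{CHLLS91}. Cai, Shore and Slaman~\cite{CSS12} proved that the theory
of $\bD_2$ is undecidable. Lempp, Liu, Liu, Ng, Peng and Wu~\cite{LLLNPW24}
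realized all finite distributive lattices as final segments of $\bD_2$, and so
obtained undecidability with three quantifier blocks. Two basic questions have
remained open (see \cite{Ar00,CSS12,AY18,Ya21}). Can $\bR$ be defined in
$\bD_2$? And what is the exact complexity of the theory of $\bD_2$? We answer
both.

We use standard facts about priority trees and low c.e.\ sets, for which we
refer to Soare~\cite{So87}. Degrees are d.c.e.\ unless we say otherwise. Their
join is written $\cup$ and is definable from the order.

\begin{definition}\label{def:main}
We write $\bmm\ll\bv$ if, whenever $\bv=\bu_0\cup\bu_1$, we have
$\bmm\le\bu_0$ or $\bmm\le\bu_1$. A degree $\bd$ is \emph{anchored} if for
every $\bz\nleq\bd$ there are $\bmm_0\ll\bv_0$ and $\bmm_1\ll\bv_1$ with
\[
\bd\le\bmm_0\cup\bmm_1\qquad\text{and}\qquad\bz\nleq\bv_0\cup\bv_1 .
\]
\end{definition}

Thus $\bmm\ll\bv$ says that no splitting of $\bv$ avoids the cone above $\bmm$.
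By the Sacks Splitting Theorem, this is impossible when $\bv$ is c.e.\ and
$\bmm>\mathbf 0$. Cooper and Li~\cite{CL02a} showed that it can happen in
$\bD_2$, and in~\cite{CL02b} they used splittings to approximate $\bR$ by a
definable class. Arslanov, Kalimullin and Lempp~\cite{AKL10} built
\emph{double bubbles}, that is, degrees $\mathbf 0<\bmm<\bv$ such that every
degree below $\bv$ is comparable with $\bmm$. The middle degree of a double
bubble is c.e., so this gives a definable class of c.e.\ degrees. However,
double bubbles are not downward dense~\cite{AKLSY17}. Approaches to defining
$\bR$ through splittings are discussed by Arslanov and Yamaleev~\cite{AY18}.
Our main theorem gives such a definition.

\begin{theorem}\label{thm:main}
A d.c.e.\ degree is c.e.\ if and only if it is the join of two anchored
degrees. In particular, $\bR$ is definable in $(\bD_2,\le)$ without parameters.
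\end{theorem}

The proof has three ingredients. The first is essentially due to
Yamaleev~\cite{Ya09}, and we include a short proof. The other two are new.

\begin{theorem}\label{thm:between}
If $\bmm\ll\bv$, then there is a c.e.\ degree $\bw$ with $\bmm\le\bw\le\bv$.
\end{theorem}

\begin{theorem}\label{thm:inf}
If $\bd$ is properly d.c.e., then there is a c.e.\ degree $\bz\nleq\bd$ which
lies below every c.e.\ degree above $\bd$.
\end{theorem}

\begin{theorem}\label{thm:low}
Every low c.e.\ degree is anchored.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every c.e.\ degree is the join of two low c.e.\ degrees (Sacks; see
\cite[VII.3]{So87}), and these are anchored by Theorem~\ref{thm:low}.

For the converse it suffices to show that anchored degrees are c.e. Suppose
that $\bd$ is anchored and properly d.c.e. Take $\bz$ from
Theorem~\ref{thm:inf}, and then $\bmm_i\ll\bv_i$ from
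Definition~\ref{def:main}. Theorem~\ref{thm:between} gives c.e.\ degrees
$\bw_i$ with $\bmm_i\le\bw_i\le\bv_i$. Now $\bw_0\cup\bw_1$ is a c.e.\ degree
above $\bd$, so $\bz\le\bw_0\cup\bw_1\le\bv_0\cup\bv_1$, a contradiction.
\end{proof}

Theorem~\ref{thm:main} makes the known definability theory of $\bR$ available
in $\bD_2$. In particular, it settles the second question.

\begin{theorem}\label{thm:arith}
The first-order theory of $(\bD_2,\le)$ is computably isomorphic to the
first-order theory of $(\mathbb N,+,\times)$.
\end{theorem}

\begin{proof}
By a theorem of Harrington and Slaman (see Nies, Shore and
Slaman~\cite{NSS98}), true arithmetic is $1$-reducible to the theory of $\bR$.
Restricting quantifiers to the formula of Theorem~\ref{thm:main} $1$-reduces
the theory of $\bR$ to that of $\bD_2$. Conversely, Turing reducibility between
d.c.e.\ sets is an arithmetical relation on their indices, so the theory of
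$\bD_2$ is $1$-reducible to true arithmetic. Now apply Myhill's Isomorphism
Theorem.
\end{proof}

Theorems~\ref{thm:between} and~\ref{thm:inf} are proved in
Sections~\ref{sec:lachlan} and~\ref{sec:above}. Sections~\ref{sec:req}
and~\ref{sec:full} contain the proof of Theorem~\ref{thm:low}.

\section{Basics on Lachlan Sets}\label{sec:lachlan}

We write $X\res u$ for the restriction of $X$ to the numbers below $u$. A
computation with use $u$ asks only about numbers below $u$; if the oracle is a
join, this applies to each component. A computation which has converged by
stage $s$ has input and use below $s$. The suffix $[s]$ means evaluation at
stage $s$, and a \emph{correct} computation is one whose oracle agrees with the
final oracle below the use. We assume $\langle z,e\rangle\ge z$.

In this section and the next, the approximation to a given d.c.e.\ set $D$ is
slowed down so that at most one number enters at each stage. Its \emph{Lachlan
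set} is
\[
B=\{s\mid\text{some number enters $D$ at stage $s$ and later leaves}\}.
\]
We enumerate $s$ into $B$ at the stage when that number leaves.

\begin{lemma}\label{lem:basic}
Let $D$ be d.c.e.\ with Lachlan set $B$.
\begin{enumerate}
\item $B$ is c.e.\ and $B\le_T D$.
\item Suppose that $A$ contains all but finitely many members of $D$, and that
every member of $A$ enters $D$ at some stage. Then $D\le_T A\oplus B$.
\item Given $t$ and $u$ with $D_t\res u\ne D\res u$, we can uniformly
$D$-compute a stage after which $D_s\res u\neq D_t\res u$ always holds.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear. For (2), a sufficiently large $z$ is in $D$ iff $z\in A$ and
the stage at which $z$ enters $D$ is not in $B$. For (3), find $x<u$ with
$D_t(x)\ne D(x)$, and then $s>t$ with $D_s(x)=D(x)$. Either $x$ has left by
stage $s$, or it has entered and belongs to $D$. In both cases it never changes
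again.
\end{proof}

The next lemma is a version of the Sacks Splitting Theorem in which a number is
reassigned when the restraint that placed it turns out to be spurious. Compare
\cite{Co92,CL02b,Ya09}.

\begin{lemma}\label{lem:split}
Let $V$ be d.c.e.\ with Lachlan set $B$, and let $Y$ be a $\Delta^0_2$ set with
$Y\nleq_T B$. Then there are d.c.e.\ sets $X_0,X_1$ with
$X_0\oplus X_1\equiv_T V$, neither of which computes $Y$.
\end{lemma}

\begin{proof}
Fix a computable approximation $(Y_s)$. For $e=2a+i$ with $i<2$, let $Q_e$ be
the requirement $Y\ne\Phi_a^{X_i}$. A \emph{restraint} issued for $Q_e$ at stage
$s$ is a pair $(u,p)$ with $p\le s$. It is \emph{valid} at $t\ge s$ if
$B_t\res(p+1)=B_s\res(p+1)$, and \emph{permanent} if it is valid at all
$t\ge s$.

Suppose that $z$ enters $V$ at stage $s(z)\le t$. The \emph{index} of $z$ at
stage $t$ is the least $e<z$ such that some restraint $(u,p)$ with $z<u$, issued
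for $Q_e$ before stage $s(z)$, is valid at $t$. If there is no such $e$, the
index is $z$. At stage $s$ we first put
\[
X_{i,s}=\{\langle z,e\rangle\mid z\in V_s,\ z\text{ has index $e$ at stage $s$,
and } e\not\equiv i\bmod 2\}.
\]
Then, for all $e=2a+i<s$ and $\ell<s$ with
$\Phi_a^{X_i}[s]\res\ell=Y_s\res\ell$, we issue for $Q_e$ a restraint $(u,p)$ of
\emph{length} $\ell$. Here $u$ is the use of these computations, and $p$ is the
largest $s(z)$ with $z\in V_s$ and $z<u$ (or $0$ if there is no such $z$).

The index of $z$ never decreases, so $X_0$ and $X_1$ are d.c.e. Once $z$ has
entered, $B$ computes its final index, so $X_i\le_T V$. Also, $z\in V$ iff
$\langle z,e\rangle\in X_0\cup X_1$ for some $e\le z$. Hence
$X_0\oplus X_1\equiv_T V$.

We show by induction on $e=2a+i$ that the permanent restraints for $Q_e$ have
bounded length and bounded use. By the induction hypothesis, only finitely many
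numbers have final index below $e$. Let all of them have entered by stage
$s_0$, and let $(u,p)$ be a permanent restraint issued for $Q_e$ at a stage
$s\ge s_0$. We claim that $X_i\res u=X_{i,s}\res u$. Consider $z<u$.
\begin{itemize}
\item If $z\in V_s$, then $s(z)\le p$. Since $B\res(p+1)$ has settled, $z$ never
leaves, and no restraint issued before $s(z)$ changes its validity after $s$.
So $z$ keeps its index.
\item If $z$ has left by stage $s$, or never enters, it contributes to neither
set.
\item If $z$ enters after $s$, its final index is at least $e$ by the choice of
$s_0$, and at most $e$ because of $(u,p)$. So it contributes nothing to $X_i$.
\end{itemize}
This proves the claim, so the computations behind such a restraint are correct.
If their lengths were unbounded, then $\Phi_a^{X_i}$ would be total and
computable from $B$. It would agree with $Y_s$ at each argument for infinitely
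many $s$, giving $Y\le_T B$. So the lengths are bounded, and therefore so are
the uses.

Finally, suppose $Y=\Phi_a^{X_i}$. For each $\ell$, one and the same pair
$(u,p)$ is issued with length $\ell$ at all large stages, and it is eventually
issued as a permanent restraint. This contradicts the bound on the lengths.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:between}]
Take a d.c.e.\ set $V\in\bv$ and let $\bw$ be the degree of its Lachlan set.
Then $\bw$ is c.e.\ and $\bw\le\bv$. If $\bmm\nleq\bw$, then
Lemma~\ref{lem:split} contradicts $\bmm\ll\bv$.
\end{proof}

\section{The C.E.\ Degrees Above a D.C.E.\ Degree}\label{sec:above}

An argument of Lachlan~\cite{La66} shows that a degree below two c.e.\ degrees
is below some c.e.\ lower bound of the two. So a properly d.c.e.\ degree is not
the infimum of finitely many c.e.\ degrees. Theorem~\ref{thm:inf} deals with all
c.e.\ upper bounds at once.

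Fix a d.c.e.\ set $D$ which is not of c.e.\ degree, with Lachlan set $B$.

\begin{lemma}\label{lem:G}
There is a uniformly c.e.\ sequence $(G_e)$ such that
\begin{enumerate}
\item $G_e\nleq_T D$ for all $e$; and
\item for each c.e.\ $W\ge_T D$ there is $a$ such that $G_e\le_T W$ uniformly in
$e\ge a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\Phi_a,W_a)$ list all pairs of a functional and a c.e.\ set, and let
$\ell(a,t)$ be the length of agreement between $\Phi_a^{W_a}[t]$ and $D_t$. Say
that $z$ is \emph{$e$-confirmed at stage $s$} if $z\in D_s$ and the following
holds for each $a\le e$: if $\ell(a,t)>z$ for some $t\le s$, then there is also
$t\le s$ with $\ell(a,t)>z$ and $z\in D_t$. Let $A_e$ be the c.e.\ set of
numbers which are $e$-confirmed at some stage, and put $G_e=A_e\setminus D$.
Since $G_e$ consists of the members of $A_e$ which leave $D$, the sequence is
uniformly c.e.

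(1) Suppose that $z\in D$ exceeds all values of those functions $\ell(a,\cdot)$,
$a\le e$, which are bounded. Each of the unbounded ones exceeds $z$ at
arbitrarily late stages, so $z\in A_e$. Thus $A_e$ contains almost all of $D$,
and $D\le_T A_e\oplus B$ by Lemma~\ref{lem:basic}(2). If $G_e\le_T D$, then
$A_e\le_T D$, because $A_e$ differs finitely from $D\cup G_e$. But then
$D\equiv_T A_e\oplus B$ has c.e.\ degree, a contradiction.

(2) Let $W=W_a$ and $D=\Phi_a^{W}$, and let $e\ge a$. If $z\in D$, then
$z\notin G_e$. If $z\notin D$, use $W$ to find a stage $t$ with $\ell(a,t)>z$ at
which the computation $\Phi_a^W(z)=0$ is correct. Then $z\notin D_t$, and
$z\notin D_{t'}$ whenever $t'\ge t$ and $\ell(a,t')>z$. If $z$ entered before
$t$, then it has left for good. If not, then it is never in $D$ at a stage with
$\ell(a,\cdot)>z$. In either case $z$ is not $e$-confirmed at any stage
$s\ge t$. So $z\in G_e$ iff $z$ is $e$-confirmed before stage $t$.
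\end{proof}

We combine the sets $G_e$ by the coding strategy of the Sacks Density Theorem
(see \cite[VIII.4]{So87}). Write $Z^{[e]}$ for the set of triples
$\langle e,z,t\rangle$ in $Z$ with first coordinate $e$.

\begin{lemma}\label{lem:Z}
There is a c.e.\ set $Z\nleq_T D$ such that $Z^{[e]}\le_T D$ for each $e$, and
$Z^{[e]}\le_T D\oplus G_e$ uniformly in $e$.
\end{lemma}

\begin{proof}
Let $(\Psi_e)$ list all functionals. Call $\langle e,z,t\rangle$
\emph{proposed} if $\Psi_e^D[t]\res(z+1)=Z_t\res(z+1)$. In that case $z<t$, and
we let $u$ be the use of these computations. A proposed triple is enumerated
into $Z$ at the first stage $s>t$, if any, with $z\in G_{e,s}$ and
$D_s\res u=D_t\res u$. Nothing else enters $Z$. Call a proposed triple
\emph{correct} if $D_t\res u=D\res u$.

Being proposed is decidable, and $D$ decides correctness. By
Lemma~\ref{lem:basic}(3), $D$ also decides whether an incorrect triple is in
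$Z$. A correct triple $\langle e,z,t\rangle$ is in $Z$ iff $z\in G_e$. Hence
$Z^{[e]}\le_T D\oplus G_e$ uniformly.

Suppose $Z=\Psi_e^D$. Then for each $z$, the oracle $D$ can find a correct
triple $\langle e,z,t\rangle$ and evaluate $Z$ on it. This gives $G_e\le_T D$,
a contradiction. So there is $y$ such that $\Psi_e^D(y)$ diverges or differs
from $Z(y)$. If $\langle e,z,t\rangle$ is correct and $z\ge y$, then
$Z_t(y)=\Psi_e^D(y)\neq Z(y)$, which is possible for only finitely many $t$. So
only finitely many $z$ occur in correct triples with first coordinate $e$, and
$Z^{[e]}\le_T D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inf}]
Let $D\in\bd$ and take $Z$ from Lemma~\ref{lem:Z}. Given a c.e.\ set
$W\ge_T D$, take $a$ from Lemma~\ref{lem:G}(2). Then $W$ computes each of the
finitely many sets $Z^{[e]}$ with $e<a$, and it computes the others uniformly.
So $Z\le_T W$.
\end{proof}

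\section{The Requirements and Conflicts}\label{sec:req}

\subsection{The requirements}

Fix a low c.e.\ set $C$ and a $\Delta^0_2$ set $Z\nleq_T C$, with computable
approximations. We build c.e.\ sets $M_0,M_1$ and d.c.e.\ sets $V_0,V_1$
meeting the following requirements:
\begin{align*}
G&:\ C\le_T M_0\oplus M_1,\\
N_e&:\ Z\ne\Psi_e^{V_0\oplus V_1},\\
S_i(U_0,U_1,\Phi_0,\Phi_1,\Omega)&:\
 U_0=\Phi_0^{V_i}\ \wedge\ U_1=\Phi_1^{V_i}\ \wedge\ V_i=\Omega^{U_0\oplus U_1}\\
 &\qquad\Longrightarrow\ M_i\le_T U_0\ \vee\ M_i\le_T U_1 .
\end{align*}
Here $i<2$, the sets $U_0,U_1$ range over an effective list of approximations
to all d.c.e.\ sets, and $\Phi_0,\Phi_1,\Omega$ range over all functionals. We
divide $G$ into subrequirements $P_x$, one for coding each value $C(x)$.

The $S_i$-requirements say that $\deg M_i\ll\deg V_i$. So meeting all the
requirements, for every d.c.e.\ set $Z\nleq_T C$, proves
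Theorem~\ref{thm:low}.

\subsection{Dates and markers}

Each stage $s\ge1$ has a \emph{coding phase} followed by a \emph{tree phase}.
Numbers are \emph{inserted} into $V_0$ and $V_1$ only in tree phases, and no
number is inserted twice. The \emph{date} $s$ is \emph{born} when the tree phase
of stage $s$ begins, and $V_i[s]$ denotes the content of $V_i$ at that moment.
A date is \emph{$i$-alive} if it has been born and is not yet in $M_i$.

To \emph{rewind $V_i$ to $r$}, where $r$ is $i$-alive, means to extract from
$V_i$ all numbers inserted at stages $\ge r$, and to enumerate into $M_i$ all
dates $\ge r$ born so far. We say that these dates \emph{die} on side $i$. There
are no other extractions from $V_i$ and no other enumerations into $M_i$. Thus
$V_i$ is d.c.e.\ and $M_i$ is c.e. We use the following facts freely.
\begin{itemize}
\item Rewinding $V_i$ to $r$ restores it to exactly $V_i[r]$. Indeed, an earlier
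extraction of a member of $V_i[r]$ would have killed $r$.
\item When a date dies on side $i$, so does every larger date that is $i$-alive
at that moment.
\item For each $n$, there are only finitely many rewindings to dates $\le n$.
\item $V_i[t]$ converges pointwise to $V_i$ as $t\to\infty$.
\end{itemize}

A \emph{marker for $x$} is a triple $(x,t_0,t_1)$ created by a strategy for
$P_x$. It is \emph{alive} while $t_0$ is $0$-alive and $t_1$ is $1$-alive. If
$x$ enters $C$ while the marker is alive, then the marker \emph{fires}: we
rewind $V_0$ to $t_0$.

\subsection{The conflicts}

This subsection is motivation only. Suppose that we insert $z$ into $V_i$ at a
time when the hypothesis of an $S_i$-requirement looks true. Then some $U_j$
must change, say by the entry of $k$. If we later rewind $V_i$ to a date just
before the insertion, then $k$ must leave $U_j$, and it cannot return. So $U_j$
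can tell whether that date dies. This is the mechanism of \cite{CL02a,AKL10}.
An $S_i$-strategy supplies the strategies below it with dates tested in this
way, all for the same $j$.

A later insertion may cause $k$ to leave $U_j$ although the date is still
alive. In that case we rewind to a moment at which $\Phi_j^{V_i}(k)=1$. Since
$k$ cannot enter $U_j$ again, this refutes the hypothesis.

The main conflict is with $G$. An $S_i$-strategy may have to wait forever, so
during a wait the lower priority markers must use untested dates. When the wait
ends, these markers must be killed. Rewinding $V_i$ would kill them, but it
would also undo the test. We therefore give each marker a date on both sides
and kill it by rewinding $V_{1-i}$. Moving markers through one of two sets in
order to protect the other goes back to Bickford and Mills; see~\cite{DN18}.

An $N$-strategy cannot kill markers in this way, since it must preserve both
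sets. It leaves them alive, and uses the lowness of $C$ to guess whether the
harmful ones will fire.

\section{The Full Construction}\label{sec:full}

\subsection{The priority tree}

Assign the requirements $P_x$, $N_e$ and $S_i(\dots)$ computably to the levels
of a tree. A $P$-node or $N$-node has one child. An $S$-node $\alpha$ has the
three children $\alpha\cat0$, $\alpha\cat1$, $\alpha\cat w$, in this order from
left to right. We say that $\delta$ \emph{extends} $\beta$ if
$\delta\supseteq\beta$, allowing equality.

A node is \emph{visited} when it receives a \emph{token}, which is a pair
$(t_0,t_1)$ of dates. We call $t_i$ the \emph{$i$-date} of the token. The node
then either passes a token to one of its children or ends the stage.

To \emph{initialize} a node is to erase its memory. Initialization does not
affect existing markers. All nodes count as initialized at stage $0$. Whenever
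a node is initialized, so are all its extensions. A \emph{fresh} number is
larger than the current stage and all numbers chosen before.

\subsection{The $S$-strategy}

Let $\alpha$ work for $S_i(U_0,U_1,\Phi_0,\Phi_1,\Omega)$. Its memory may
contain a \emph{witness} $z$, a \emph{base} $b$ with an associated length
$\ell$, a \emph{response} $(j,k)$, and finitely many \emph{saved} dates. For
each outcome $o$, it also keeps the list of tokens passed to $\alpha\cat o$
since that node was last initialized.

To \emph{clear} $o$, the node $\alpha$ does the following. If the $(1-i)$-date
of some token on the list for $o$ is $(1-i)$-alive, it rewinds $V_{1-i}$ to the
least such date. In any case, it then initializes all extensions of
$\alpha\cat o$ and empties the list. Afterwards the $(1-i)$-dates of all tokens
that were on the list are dead on side $1-i$.

Suppose that $\alpha$ receives a token with $i$-date $t$ at stage $s$. It
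follows the first applicable case. All computations mentioned must have
converged by stage $s$.
\begin{enumerate}
\item[(S1)] There are a saved $i$-alive date $r$ and numbers $j<2$ and $k$ such
that $\Phi_j^{V_i[r]}(k)=1$, while $k$ has entered and left $U_j$ by stage $s$.
Then $\alpha$ \emph{refutes}: it clears all three outcomes, rewinds $V_i$ to
$r$, erases its own memory, and ends the stage. (This does not count as an
initialization of $\alpha$.)

\item[(S2)] $\alpha$ has no witness, or it has a base which is no longer
$i$-alive. Then it discards its witness, base and response, if any, chooses a
fresh witness $z$, and ends the stage.

\item[(S3)] $\alpha$ has no base. Suppose that for some $\ell$ with $z<\ell<s$,
\[
\Phi_j^{V_i[t]}\res\ell=U_{j,s}\res\ell\quad(j=0,1),\qquad
\Omega^{U_{0,s}\oplus U_{1,s}}(z)=0\text{ with use}\le\ell .
\]
Then $\alpha$ \emph{attacks}: it makes $t$ its base, with length $\ell$, saves
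$t$, clears $w$, inserts $z$ into $V_i$, and ends the stage. If there is no
such $\ell$, it passes the token to $\alpha\cat w$.

\item[(S4)] $\alpha$ has a base $b$ but no response. Suppose that for some $j<2$
and $k<\ell$,
\[
\Phi_j^{V_i[b]}(k)=0,\qquad\Phi_j^{V_i[t]}(k)=1,\qquad k\in U_{j,s}.
\]
Then $\alpha$ records the response $(j,k)$, saves $t$, clears all outcomes to
the right of $j$, and ends the stage. If there is no such pair, it passes the
token to $\alpha\cat w$.

\item[(S5)] $\alpha$ has a base $b$ and a response $(j,k)$. Then $\alpha$
\emph{releases $(b,k)$ to $j$}: it clears all outcomes to the right of $j$
again, replaces the $i$-date of the token by $b$, passes the result to
$\alpha\cat j$, and discards its witness, base and response.
\end{enumerate}
The clearing in (S5) causes no rewinding, since the lists concerned were
emptied at the previous visit. Note also that whenever $\alpha$ clears an
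outcome, it clears all outcomes to the right of it.

\subsection{The $P$-strategy}

Let $\pi$ work for $P_x$ and receive $(t_0,t_1)$ at stage $s$. It passes the
token on if $x\in C_s$, or if a marker that it has created since its last
initialization is still alive. Otherwise $\pi$ \emph{acts}: it creates the
marker $(x,t_0,t_1)$ provided that $t_0\ge x$, and in any case it initializes
all its proper extensions and ends the stage.

\subsection{The $N$-strategy}

We use Robinson's guessing method (see \cite[XI.3]{So87}). The construction
enumerates sets $T_{\nu,n,k}$ of binary strings. By the lowness of $C$ and the
Recursion Theorem, we may assume that we have a computable $\{0,1\}$-valued
function $g$ such that $\lim_t g(\nu,n,k,t)$ exists, and equals $1$ iff
$T_{\nu,n,k}$ contains an initial segment of $C$.

Let $\nu$ work for $N_e$, and let $n$ be the last stage at which it was
initialized. Its memory is a finite set of pairs $(k,\sigma)$. A number $k$ is
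\emph{secured} at stage $s$ if $\sigma\subset C_s$ for some remembered pair
$(k,\sigma)$.

When visited at stage $s$, the node takes the least $k$ which is not secured,
and checks whether
\[
\Psi_e^{V_0\oplus V_1}[s]\res(k+1)=Z_s\res(k+1).
\]
If so, let $u$ be the use of these computations. Let $p$ be the last stage at
which a member of $V_0[s]$ below $u$ was inserted (or $0$ if there is none), and
put $\sigma=C_s\res(p+1)$. The node enumerates $\sigma$ into $T_{\nu,n,k}$ and
finds the least $t\ge s$ with $\sigma\not\subset C_t$ or $g(\nu,n,k,t)=1$. Such
a $t$ exists by the choice of $g$. If $\sigma\subset C_t$, then $\nu$ \emph{acts
for $k$}: it remembers $(k,\sigma)$, initializes all its proper extensions, and
ends the stage. In all other cases it passes the token on.

\subsection{The construction}

In the coding phase of stage $s$, as long as there is an alive marker
$(x,t_0,t_1)$ with $x\in C_s$, we fire one by rewinding $V_0$ to $t_0$. In the
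tree phase, the root receives the token $(s,s)$, and the nodes follow their
strategies. An $S$-node ends the stage on its first visit, so every stage
terminates. Any node that inserts or rewinds also ends the stage.

The \emph{author} of a rewinding is the $S$-node which performs it, or the
$P$-node which created the marker that fires. A rewinding of $V_i$ is always to
the $i$-date of a token received by its author. For an $S$-node, this is a token
received since its last initialization.

\subsection{The verification}

We begin with three lemmas which limit the interference between nodes.

\begin{lemma}\label{lem:token}
Suppose that $\beta$ receives a token with $i$-date $t$ at stage $s$.
\begin{enumerate}
\item At that moment $t$ is $i$-alive. Moreover $t\le s$, and $t$ exceeds every
earlier stage at which $\beta$ was visited or initialized.
\item If $\eta\subseteq\beta$, then $t$ is the $i$-date of a token which $\eta$
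has received since it was last initialized.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|\beta|$, the case of the root being clear. A child is
visited or initialized only at stages at which its parent is visited or
initialized. So both statements are inherited by a date which is passed on
unchanged.

In the remaining case $\beta=\alpha\cat j$, and $t$ is a base which $\alpha$
received at the stage $s'$ of its last attack. It is $i$-alive because (S2) did
not apply. From stage $s'$ until the present visit, $\beta$ has been neither
visited nor initialized, and no $\eta\subseteq\alpha$ has been initialized. So
both statements follow from the induction hypothesis for $\alpha$ at stage $s'$.
\end{proof}

In particular, the $i$-dates of the successive tokens received by a node are
strictly increasing.

\begin{lemma}\label{lem:clear}
Suppose that an $S$-node $\alpha$ clears $o$ at stage $s$ and is not initialized
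at any stage in $(s_0,s]$. Then no extension of $\alpha\cat o$ is the author of
a later rewinding to a date in $(s_0,s]$.
\end{lemma}

\begin{proof}
Let $\alpha$ work for an $S_i$-requirement. By Lemma~\ref{lem:token}(1), all
dates which extensions of $\alpha\cat o$ receive later exceed $s$. So we need
only consider a marker which was created by such a node before stage $s$ and has
a date above $s_0$. It was created after $s_0$. By Lemma~\ref{lem:token}(2), its
$(1-i)$-date was then the $(1-i)$-date of a token on the list for $o$. The next
clearing of $o$, which occurs by stage $s$, leaves this date dead. So the marker
cannot fire afterwards.
\end{proof}

\begin{lemma}\label{lem:protect}
Suppose that $\beta$ is initialized for the last time at stage $s_0$ and is
visited at stage $s>s_0$. From the moment of this visit on, the following hold.
\begin{enumerate}
\item If $V_i$ is rewound to a date $r\in(s_0,s]$, then the author extends
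$\beta$, and $r$ is the $i$-date of a token received by $\beta$ at a stage in
$(s_0,s]$.
\item If a number $\le s$ is inserted, then the inserting node extends $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta$ be the author or the inserting node. We rule out each position of
$\delta$ other than $\delta\supseteq\beta$.

Suppose that $\delta$ is to the left of $\beta$. Each visit to $\delta$ involves
a release which initializes $\beta$. So $\delta$ is not visited after $s_0$, and
all dates it has received are at most $s_0$.

Suppose that $\delta$ is to the right of $\beta$. At stage $s$, the node at which
they branch makes a release and clears the outcome leading to $\delta$. So
Lemma~\ref{lem:clear} applies, and all later witnesses of $\delta$ exceed $s$.

Suppose that $\delta\subsetneq\beta$. If $\delta$ is a $P$-node, it creates no
marker after $s_0$, since this would initialize $\beta$. If $\delta$ is an
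$S$-node with $\delta\cat o\subseteq\beta$, it never clears $o$ after $s_0$. So
it never refutes after $s_0$, and it clears only outcomes to the right of $o$.
If $o=w$, it therefore neither rewinds nor attacks after $s_0$. If $o\ne w$,
then at stage $s$ it clears the outcomes to the right of $o$ and discards its
witness. All dates entering those lists later, and all its later witnesses,
exceed $s$.

Hence $\delta\supseteq\beta$. In (1), Lemma~\ref{lem:token}(2) shows that $r$ is
the $i$-date of a token received by $\beta$. By Lemma~\ref{lem:token}(1), this
happened at a stage in $(s_0,s]$.
\end{proof}

Call a node \emph{true} if it is visited infinitely often and initialized only
finitely often. The root is true, and we will show that every true node has a
true child. For the true node under discussion, $s_0$ denotes the stage of its
last initialization. We fix $s_1>s_0$ such that no rewinding to a date $\le s_0$
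occurs after stage $s_1$. For rewindings after $s_1$, the lower bound on the
date in Lemmas~\ref{lem:clear} and~\ref{lem:protect} is then automatic.

\begin{lemma}\label{lem:P}
A true $P_x$-node $\pi$ has a true child. If $x\notin C$, then some marker for
$x$ stays alive forever.
\end{lemma}

\begin{proof}
Suppose that $\pi$ creates a marker at a stage $s>s_1$. We claim that every
marker created by an extension of $\pi$ at a stage in $(s_0,s)$ is dead by then.
For markers of $\pi$ itself, this is a condition for acting. A marker of a
proper extension was created while some marker $m$ of $\pi$ was alive. By
Lemma~\ref{lem:token}(1), its dates exceed those of $m$, because its creator was
initialized when $m$ was created. So the rewinding which killed $m$ killed it as
well. This proves the claim.

All dates received after $s$ by proper extensions of $\pi$ exceed $s$. So by
Lemma~\ref{lem:protect}(1), the new marker can die only by firing, in which case
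$x\in C$. Hence $\pi$ creates at most one marker after $s_1$. Since the dates it
receives tend to infinity, it acts only finitely often, and its child is true.
If $x\notin C$, then at all late visits $\pi$ passes the token because one and
the same marker is alive.
\end{proof}

\begin{lemma}\label{lem:N}
A true $N_e$-node $\nu$ has a true child, and $Z\ne\Psi_e^{V_0\oplus V_1}$.
\end{lemma}

\begin{proof}
We consider only actions after $s_0$, and call an action \emph{correct} if its
string $\sigma$ is an initial segment of $C$. A correct action for $k$ secures
$k$ forever. Enumerating an initial segment of $C$ into $T_{\nu,s_0,k}$ always
leads to a correct action. So if there is no correct action for $k$, then
$\lim_t g(\nu,s_0,k,t)=0$. In either case $\nu$ acts for $k$ only finitely
often.

Suppose that $\nu$ acts correctly at a stage $s>s_1$, with parameters $u$ and
$p$. We claim that $V_0\res u$ and $V_1\res u$ never change again. By
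Lemma~\ref{lem:protect}(2) and the initialization at stage $s$, no number below
$u$ is inserted later. An extraction of a number present at stage $s$ requires a
rewinding to a date $r\le s$. By Lemma~\ref{lem:protect}(1) and the
initialization, this can only be the firing of a marker $(x,r,t_1)$ for some $x$
which enters $C$ after stage $s$. Then $r\ge x>p$, so the rewinding leaves
$V_0\res u$ unchanged, and it does not affect $V_1$. This proves the claim.

Suppose that there is a correct action for every $k$. Given $y$, the oracle $C$
can find a correct action after $s_1$ for some $k\ge y$, and so obtain the final
value $\Psi_e^{V_0\oplus V_1}(y)$. This value equals $Z_s(y)$ at each of the
infinitely many stages $s$ of such actions. Thus $Z\le_T C$, a contradiction.

So let $k$ be least with no correct action. At all late stages $k$ is the least
number which is not secured, and so $\nu$ eventually stops acting. Its child is
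therefore true. If $Z=\Psi_e^{V_0\oplus V_1}$, then at all late visits the check
for $k$ succeeds with the same $u$ and $p$. Eventually $\sigma\subset C$, which
gives a correct action for $k$, a contradiction.
\end{proof}

In the next three lemmas, $\alpha$ is a true node for
$S_i(U_0,U_1,\Phi_0,\Phi_1,\Omega)$.

\begin{lemma}\label{lem:refute}
If $\alpha$ refutes at a stage $s>s_1$, then $\alpha\cat w$ is true and the
hypothesis of its requirement is false.
\end{lemma}

\begin{proof}
Let $r,j,k$ be as in (S1). After the refutation, no extension of $\alpha$ has a
witness, and $\alpha$ remembers no dates. By Lemmas~\ref{lem:clear}
and~\ref{lem:protect}, there is no later rewinding to a date $\le s$ and no
later insertion of a number $\le s$. So $V_i\res s=V_i[r]\res s$ from then on.
Thus $\Phi_j^{V_i}(k)=1$ while $k\notin U_j$, and the hypothesis is false.

Also, $\Phi_j^{V_i[t]}(k)=1$ for all $t>s$, and the next witness of $\alpha$
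exceeds $k$. So $\alpha$ never attacks again and saves no further dates. After
choosing that witness, it passes every token to $\alpha\cat w$ and never clears
an outcome.
\end{proof}

\begin{lemma}\label{lem:outcome}
Suppose that $\alpha$ does not refute after $s_1$. Let $o$ be the least $j<2$ to
which $\alpha$ releases infinitely often, and let $o=w$ if there is none. Then
$\alpha\cat o$ is true. If the hypothesis of the requirement holds, then
$o\ne w$.
\end{lemma}

\begin{proof}
The nodes below the outcomes to the left of $o$ are visited at only finitely
many stages, and so they create only finitely many markers. Choose $s_2>s_1$
after which none of them is visited or is the author of a rewinding.

Suppose that $\alpha$ clears $o$ at a stage $s>s_2$. Then it also clears the
outcomes to the right of $o$, and it rewinds $V_i$ only when it refutes. So by
Lemmas~\ref{lem:clear} and~\ref{lem:protect}(1), $V_i$ is never again rewound to
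a date $\le s$. In particular, the current base of $\alpha$ stays $i$-alive.

It follows that $\alpha$ records no response $(j,k)$ with $j$ to the left of $o$
after $s_2$, since it would release to $j$ at its next visit. The only other way
to clear $o$ after $s_2$ is an attack, when $o=w$. After such an attack the base
stays alive and no response is recorded, so there is no further attack. Hence
$\alpha\cat o$ is initialized only finitely often. If $o\neq w$, it is visited
infinitely often by definition. If $o=w$, then $\alpha$ eventually keeps a fixed
witness $z$ and passes every token to $\alpha\cat w$. So $\alpha\cat o$ is true.

Now suppose that $o=w$ and that the hypothesis holds. If $\alpha$ never attacks
with its final witness $z$, then $z\notin V_i$. As the $i$-dates received by
$\alpha$ tend to infinity, the condition in (S3) holds at all late visits, a
contradiction.

So $\alpha$ attacks with $z$ at some stage $s'$, with a base $b$ which stays
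$i$-alive and with length $\ell$. An extraction of $z$ would require a rewinding
of $V_i$ to a date $r\le s'$. Then either $r\le s_0<b$, or $r\le b$ by
Lemmas~\ref{lem:protect}(1) and~\ref{lem:token}(1). Either way $b$ would die.
Hence $z\in V_i$ and $\Omega^{U_0\oplus U_1}(z)=1$. So there are $j<2$ and
$k<\ell$ with
\[
U_j(k)\ne U_{j,s'}(k)=\Phi_j^{V_i[b]}(k).
\]
If $k\in U_{j,s'}$, then $k$ leaves $U_j$, and (S1) applies with $r=b$ at all
late visits. If $k\notin U_{j,s'}$, then $\Phi_j^{V_i}(k)=U_j(k)=1$, and the
condition in (S4) holds at all late visits. Both are impossible.
\end{proof}

\begin{lemma}\label{lem:reduce}
If $o=j<2$ in Lemma~\ref{lem:outcome}, then $M_i\le_T U_j$.
\end{lemma}

\begin{proof}
Fix $s^*\ge s_1$ after the last initialization of $\alpha\cat j$. Consider a pair
$(b,k)$ with $b>s^*$ which $\alpha$ releases to $j$. Let $s'$ be the stage of the
corresponding attack and $s''$ the stage of the response, and let $t$ be the date
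saved at $s''$. Thus
\[
k<s',\qquad \Phi_j^{V_i[b]}(k)=0\text{ with use below }s',\qquad
\Phi_j^{V_i[t]}(k)=1,\qquad k\in U_{j,s''}.
\]

\emph{Claim 1. If $b\notin M_i$, then $k\in U_j$.}

We first show that $t\notin M_i$. Otherwise $V_i$ is rewound after stage $s''$
to a date $r$ with $b<r\le t$. By Lemma~\ref{lem:protect}(1), the author extends
$\alpha$, and $r$ is the $i$-date of a token which $\alpha$ received at a stage
in $(s',s'']$. The author is not $\alpha$, which does not refute. By
Lemma~\ref{lem:clear}, it does not lie below an outcome to the right of $j$. So
it extends $\alpha\cat0$ or $\alpha\cat1$, and by Lemma~\ref{lem:token}(2), $r$
is a base of $\alpha$. But $\alpha$ does not attack at any stage in $(s',s'']$,
a contradiction.

So $t$ remains saved and $i$-alive. If $k$ left $U_j$, then $\alpha$ would
refute by (S1). This proves Claim~1.

\emph{Claim 2. If $V_i$ is rewound to $b$ after the release, and is never
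rewound to a smaller date afterwards, then $k\notin U_j$.}

Let $s^+$ be the stage of the first attack of $\alpha$ after this rewinding; it
exists because $\alpha$ releases infinitely often. Let $b^+$ be its base. Since
$b^+>b$ and $b^+$ is $i$-alive at $s^+$, the date $b^+$ is born after the
rewinding.

Any base held by $\alpha$ at the moment of the rewinding exceeds $b$, and so it
dies. Therefore $\alpha$ makes no release between the rewinding and the attack
at $s^+$, and no extension of $\alpha\cat0$ or $\alpha\cat1$ is visited in this
period. The extensions of $\alpha\cat w$ were initialized at stage $s'$, so
their witnesses exceed $s'$. By Lemma~\ref{lem:protect}(2), no number $\le s'$
is inserted in this period. No member of $V_i[b]$ is extracted either. Hence
$V_i[b^+]\res s'=V_i[b]\res s'$, and $\Phi_j^{V_i[b^+]}(k)=0$.

The witness used at $s^+$ was chosen after $s'$, so it exceeds $k$. The
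condition in (S3) now gives $k\notin U_{j,s^+}$. Since $k\in U_{j,s''}$, the
number $k$ has left $U_j$ for good. This proves Claim~2.

We can now compute $M_i$. Fix $s^{**}>s^*$ after which there is no rewinding to
a date $\le s^*$. Given a date $p$, find a stage $s>\max(p,s^{**})$ at which
$\alpha\cat j$ is visited. If $p$ has entered $M_i$ by the end of stage $s$, we
are done. Otherwise, let $F$ be the finite set of all $k$ such that some pair
$(b,k)$ has been released to $j$ by stage $s$, where $s^*<b\le p$ and $b$ is
$i$-alive at the end of stage $s$. We show that
\[
p\in M_i\iff F\not\subseteq U_j .
\]
If some $k\in F$ is not in $U_j$, then by Claim~1 its base dies after stage $s$,
and $p$ dies with it. Conversely, suppose that $p\in M_i$. Let $r$ be the least
date to which $V_i$ is rewound after stage $s$. Then $s^*<r\le p$, and $r$ is
$i$-alive at the end of stage $s$. By Lemma~\ref{lem:protect}(1) applied to
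$\alpha\cat j$, some pair $(r,k)$ was released to $j$ by stage $s$. So
$k\in F$, and $k\notin U_j$ by Claim~2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
By Lemmas~\ref{lem:P}--\ref{lem:outcome}, there is a true node at every level of
the tree. The $N$-requirements are met by Lemma~\ref{lem:N}, and the
$S$-requirements are met by Lemmas~\ref{lem:refute}--\ref{lem:reduce}.

For $G$, given $x$, run the construction until either $x$ enters $C$, or a
marker $(x,t_0,t_1)$ is created with $t_0\notin M_0$ and $t_1\notin M_1$. This
search is computable in $M_0\oplus M_1$, and it halts by Lemma~\ref{lem:P}. In
the second case the marker is alive forever, so $x\notin C$, since otherwise it
would fire. Hence $C\le_T M_0\oplus M_1$.
\end{proof}

\section{Final remarks}

Nies, Shore and Slaman~\cite{NSS98} proved that the classes of low$_n$ degrees
for $n\ge2$ and of high$_n$ degrees for $n\ge1$ are definable in $\bR$.
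Theorem~\ref{thm:main} therefore yields the following.

\begin{corollary}
The following classes are definable in $\bD_2$ without parameters: the properly
d.c.e.\ degrees, the low$_n$ c.e.\ degrees for each $n\ge2$, and the high$_n$
c.e.\ degrees for each $n\ge1$. Every automorphism of $\bD_2$ restricts to an
automorphism of $\bR$.
\end{corollary}

Our proof does not settle the corresponding questions for the $n$-c.e.\ degrees
with $n\ge3$. Each of its three parts uses the fact that a number which has left
a d.c.e.\ set cannot return. The most serious use seems to be in
Theorem~\ref{thm:between}, since the Lachlan set of a $3$-c.e.\ set need not
have c.e.\ degree.

\end{document}
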